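\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\eps}{\varepsilon}

\title[Area minimizing hypersurfaces mod $3$ in dimension four]{Regularity of area minimizing hypersurfaces modulo $3$ in four-dimensional manifolds}
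\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study area minimizing hypersurfaces modulo $3$, which locally are the interfaces of least-area partitions into three phases. We prove a Bernstein-type theorem for stable triple junction cones in $\R^4$ of density at most three, and we show that all minimizing cones satisfy this density bound. Hence a minimizing hypercone mod $3$ in $\R^4$ is a hyperplane or a union of three half-hyperplanes. This answers a question of Minter and Stanbury for modulus $3$ in dimension four. As an application, we extend Taylor's 1973 theorem from $\R^3$ to four-manifolds: all interior singularities are smooth triple junctions. For $n$-dimensional minimizers, the bound on the dimension of the remaining singular set improves from $n-3$ to $n-4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^{n+1}$ be a smooth Riemannian manifold. An area minimizing hypersurface mod $3$ in $M$ is an $n$-dimensional solution of Plateau's problem with coefficients in $\Z_3$. With these coefficients, three sheets can end on a common edge without creating any boundary, as they do in soap films. Locally, such a hypersurface is the same thing as the interface of a least-area partition into three phases. The basic singular example is $\bY\times\R^{n-1}$, where $\bY\subset\R^2$ consists of three rays meeting at $120^\circ$. We call a cone \emph{standard} if it is a hyperplane or a rotation of $\bY\times\R^{n-1}$.

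Existence goes back to Fleming's work \cite{Fle} in the 1960s. In 1973, Taylor \cite{Tay} proved that a minimizing surface mod $3$ in $\R^3$ is smooth in the interior except along curves of triple junctions. Twenty years later, Simon \cite{Sim} proved a regularity theorem near $\bY\times\R^{n-1}$ in every dimension. Write $\cS(T)$ for the set of interior singular points of a minimizer $T$ that are not triple junctions. The theorems of Taylor and Simon, together with that of Naber and Valtorta \cite{NV}, show that $\cS(T)$ is $(n-3)$-rectifiable with locally finite $\mH^{n-3}$ measure; see \cite[Theorem 1.7]{DHMSS}. As far as we know, this has remained the best bound. It allows isolated singularities of unknown type in a four-manifold.

For integer coefficients, such singularities were excluded by Almgren \cite{Alm} in 1966, and Simons \cite{Sims} then excluded singular cones up to $\R^7$. In recent years a structure theory for all moduli $p$ has been developed by De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{DHMSS} and by Minter and Wickramasekera \cite{MW}, but it contains no counterpart of Almgren's theorem. Minter and Stanbury \cite[Question 6]{MS} ask whether there are minimizing hypercones mod $p$ with trivial spine in $\R^{n+1}$ for $4\le n+1\le 6$. The closest rigidity results known to us are those of G.~Wang \cite{W1,W2}, who showed that complete orientable stable Plateau surfaces in $\R^3$ with quadratic area growth are flat, and of Chodosh, Edelen and Li \cite{CEL} on capillary cones, where one sheet meets a fixed wall. In this paper we prove the counterpart of Almgren's theorem for $p=3$.

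The link of a minimizing cone mod $3$ in $\R^4$ is a \emph{minimal triple junction surface} $X\subset\mS^3$. Informally, $X$ consists of three compact minimal surfaces, possibly disconnected, that meet at $120^\circ$ along their common boundary and divide $\mS^3$ into three phases. The components of $\mS^3\setminus X$ are called \emph{chambers}; a phase may contain several of them. The cone over $X$ has density $\Area(X)/4\pi$. Precise definitions are in Sections \ref{sec:prelim} and \ref{sec:variations}.

Our first result is a Bernstein-type theorem in which the cone is only assumed to be stable.

\begin{theorem}\label{thm:main1}
Let $X\subset\mS^3$ be a minimal triple junction surface whose cone $\bC$ is stable. If $X$ has at most five chambers, or if the density of $\bC$ is at most $3$, then $\bC$ is standard.
\end{theorem}

The classical proofs do not carry over. A normal variation of $X$ is a triple of functions whose sum vanishes on the junction. The function $|A|$ used by Simons does not have this property. Also, the three sheets do not glue to a Riemann surface carrying a Hopf differential, as Almgren's argument would require.

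We count dimensions instead. Let $Q$ be the quadratic form \eqref{eq:Q}, for which stability of the cone gives $Q\ge-\frac14$. The main step is to show that this lower bound forces $Q$ to be \emph{positive} on all variations orthogonal to the locally constant ones. To prove this, we insert vector-valued test functions into the stability inequality, and then insert them again into the improved inequality that results. If $X$ has $N$ chambers, the locally constant variations form a space of dimension at most $N-1$. If $X$ is not flat, then $Q\le0$ on a space of dimension five. So $N\ge6$, and the Gauss--Bonnet formula makes the density larger than $3$.

Two ingredients of this argument are borrowed. The use of coordinates of $1$-forms as test functions comes from Ros \cite{Ros} and Savo \cite{Savo}; see also \cite{ACS}. Locally constant variations, and the cancellation of their junction terms after summing, were used by Milman and Neeman \cite{MN} and by Wang \cite{W2}.

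A comparison argument shows that minimizing cones in $\R^4$ have density less than $3$. This leads to our second result.

\begin{theorem}\label{thm:main2}
Let $T\neq0$ be an area minimizing hypersurface mod $3$ in $\R^4$ without boundary mod $3$. Then, up to a rigid motion, $\spt T$ is $\R^3$ or $\bY\times\R^2$. In particular, every nonzero area minimizing hypercone mod $3$ in $\R^4$ without boundary is standard.
\end{theorem}

The main application is the following regularity theorem.

\begin{theorem}\label{thm:main3}
Let $T$ be an area minimizing hypersurface mod $3$ in an open subset $\Omega$ of a smooth Riemannian manifold $M^{n+1}$, without boundary mod $3$ in $\Omega$.
\begin{itemize}
\item[(i)] If $n=3$, then $\cS(T)=\emptyset$. That is, near each of its points in $\Omega$, $\spt T$ is either a smooth minimal hypersurface or three smooth minimal hypersurfaces meeting at $120^\circ$ along a smooth common boundary.
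\item[(ii)] If $n\geq4$, then $\cS(T)$ is countably $(n-4)$-rectifiable and has locally finite $\mH^{n-4}$ measure. In particular, it is locally finite if $n=4$.
\end{itemize}
\end{theorem}

\begin{remark}
By (i), every mass minimizing cycle in a class of $H_3(M;\Z_3)$, where $M$ is a closed four-manifold, is smooth apart from triple junctions. No genericity of the metric is needed. We do not claim that $n-4$ is sharp. Our proof uses that the link is two-dimensional and that its junctions have three sheets, and it does not address the other cases of \cite[Question 6]{MS}.
\end{remark}

\subsection{Organization}
Section \ref{sec:prelim} collects known facts about minimizers and describes their links. In Section \ref{sec:variations} we state the stability inequality and evaluate it on translations and on locally constant functions. Section \ref{sec:positivity} contains the positivity result for $Q$, and Theorem \ref{thm:main1} is deduced from it in Section \ref{sec:bernstein}. In Section \ref{sec:regularity} we bound the density and prove Theorems \ref{thm:main2} and \ref{thm:main3}. The stability inequality is derived in Appendix \ref{app}.

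\section{Preliminary}\label{sec:prelim}

\subsection{Area minimizing hypersurfaces mod $3$}
We refer to \cite{Fed,Fle,DHMSS} for currents mod $3$. By a \emph{minimizer} in $\Omega$ we mean a locally rectifiable current mod $3$ of codimension one, without boundary in $\Omega$, whose mass cannot be decreased by adding the boundary of a chain compactly supported in $\Omega$. Mass, boundary and support are all taken mod $3$. A minimizer induces a stationary varifold of multiplicity one, so the monotonicity formula applies to it.

Let $T$ be a minimizer in $\R^{n+1}$. Then $T$ is the boundary of a top-dimensional chain, that is, of a function $\omega:\R^{n+1}\to\Z_3$. This function is locally constant off $\spt T$, and $\|T\|$ is the restriction of $\mH^n$ to its jump set. We call the open sets $\{\omega=j\}\setminus\spt T$ the \emph{phases} of $T$. Let $G$ be a bounded smooth open set. Replacing $\omega$ by a constant in $G$, we obtain
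\begin{equation}\label{eq:comparison}
\|T\|(G)\le\mH^n(\partial G\setminus E)\qquad\text{for each of the three phases }E.
\end{equation}

We will use the following known results.

\begin{theorem}\label{thm:known}
Let $T_i$ be minimizers in the ball $B_1\subset\R^{n+1}$ for smooth metrics that converge smoothly to the Euclidean one.
\begin{itemize}
\item[(a)] \textup{(See \cite{Fed,DHMSS}.)} If the masses are bounded, then a subsequence converges locally, as flat chains and as varifolds, to a Euclidean minimizer. In particular, tangent cones are minimizers. Moreover, if a product $\bC'\times\R^k$ is a minimizer, then so is $\bC'$.
\item[(b)] \textup{(Allard \cite{All}, Simon \cite{Sim}; see also \cite{CES,DHMSS}.)} Suppose that $T_i$ converges to a standard cone. Then, for large $i$, $\spt T_i\cap B_{1/2}$ is a $C^{1,\alpha}$ perturbation of that cone. In particular, $\cS(T_i)\cap B_{1/2}=\emptyset$, and $T_i$ has triple junction points if the cone is not a hyperplane.
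\item[(c)] \textup{(Kinderlehrer--Nirenberg--Spruck \cite{KNS}, Krummel \cite{Kru}.)} Near a $C^{1,\alpha}$ triple junction of a minimizer, the junction is smooth and the three sheets are smooth up to it.
\item[(d)] \textup{(Taylor \cite{Tay}.)} Every nonzero minimizing cone in $\R^3$ is standard.
\end{itemize}
\end{theorem}

\subsection{Minimal triple junction surfaces}

\begin{definition}\label{def:X}
A \emph{minimal triple junction surface} is a nonempty compact set $X\subset\mS^3$, together with a partition of $\mS^3\setminus X$ into three possibly empty open sets $E_j$, $j\in\Z_3$, called phases, such that near each point of $X$ one of the following holds.
\begin{itemize}
\item[(i)] $X$ is a smooth embedded minimal surface, and its two sides lie in different phases.
\item[(ii)] $X$ consists of three minimal surfaces that are smooth up to a common boundary arc and meet there at $120^\circ$, and the three sectors lie in different phases.
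\end{itemize}
\end{definition}

\begin{lemma}\label{lem:link}
If $\bC\ne0$ is a minimizing cone in $\R^4$, then $X=\spt\bC\cap\mS^3$ is a minimal triple junction surface.
\end{lemma}

\begin{proof}
A tangent cone to $\bC$ at a point other than the origin splits off a line, so it is standard by Theorem \ref{thm:known}(a),(d). By parts (b) and (c), $\spt\bC\setminus\{0\}$ is smooth apart from smooth triple junctions. The sheets, the junctions and the phases are invariant under dilations. Intersecting them with $\mS^3$ gives the lemma.
\end{proof}

Fix a minimal triple junction surface $X$. The points of type (ii) form a finite, possibly empty, union $\Gamma$ of disjoint smooth circles. Each $\Sigma_j=\partial E_j\cap\partial E_{j+1}$ is a compact minimal surface with boundary $\Gamma$. Let $\Sigma$ be the \emph{disjoint} union of the three $\Sigma_j$, and call its components \emph{faces}. For a function $\varphi$ on $\Sigma$, we write $\varphi_j$ for its restriction to $\Sigma_j$. Thus $\int_{\partial\Sigma}\varphi=\int_\Gamma\sum_j\varphi_j$.

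We denote by $x$ the position vector in $\R^4$, by $D$ the derivative of $\R^4$-valued functions along $\Sigma$, and by $\nabla$ the Levi-Civita connection of $\Sigma$. Let $\nu_j$ be the unit normal of $\Sigma_j\subset\mS^3$ pointing from $E_j$ to $E_{j+1}$, and let $A(v,w)=-D_v\nu\cdot w$. Since $\Sigma$ is a minimal surface in $\mS^3$, we have
\begin{equation}\label{eq:minimal}
A^2=\tfrac12|A|^2\operatorname{Id},\qquad K=1-\tfrac12|A|^2,\qquad \Delta\nu=-|A|^2\nu,
\end{equation}
where $K$ is the Gauss curvature.

Along $\Gamma$, let $s$ be arc length, $\tau$ the unit tangent, and $k$ the curvature vector of $\Gamma$ in $\mS^3$. Let $\eta_j$ be the outward unit conormal of $\Sigma_j$, so that $\kappa_j=-k\cdot\eta_j$ is the geodesic curvature of $\partial\Sigma_j$. The phases occur in cyclic order around $\Gamma$. Hence there is a single rotation $J$ by $90^\circ$ of the normal bundle of $\Gamma$ with $\nu_j=J\eta_j$ for all $j$. The angle condition gives
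\begin{equation}\label{eq:balance}
\sum_j\eta_j=0,\qquad\sum_j\nu_j=0,\qquad\sum_j\kappa_j=0.
\end{equation}

\begin{lemma}\label{lem:common}
The vector $\xi=D_{\eta_j}\nu_j+\kappa_j\nu_j$ along $\Gamma$ does not depend on $j$.
\end{lemma}

\begin{proof}
The frames $(\eta_j,\nu_j)$ differ by constant rotations, so $\mu=A_j(\tau,\eta_j)=D_\tau\eta_j\cdot\nu_j$ does not depend on $j$. By minimality, $A_j(\eta_j,\eta_j)=-A_j(\tau,\tau)=-k\cdot\nu_j$. Therefore
\[
D_{\eta_j}\nu_j+\kappa_j\nu_j=-\mu\tau+(k\cdot\nu_j)\eta_j-(k\cdot\eta_j)\nu_j=-\mu\tau-Jk.\qedhere
\]
\end{proof}

\section{Variations of triple junction cones}\label{sec:variations}

\subsection{The stability inequality}
We write $\lan\cdot,\cdot\ran$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Sigma)$. The space of admissible normal variations is
\[
\W=\Big\{\varphi\in H^1(\Sigma):\ \sum_j\varphi_j=0\text{ on }\Gamma\Big\}.
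\]
On $\W$ we consider the continuous bilinear form
\begin{equation}\label{eq:Q}
Q(\varphi,\psi)=\int_\Sigma\big(\nabla\varphi\cdot\nabla\psi-|A|^2\varphi\psi\big)+\int_{\partial\Sigma}\kappa\,\varphi\psi,
\end{equation}
and we set $Q(\varphi)=Q(\varphi,\varphi)$.

\begin{definition}
The cone over $X$ is \emph{stable} if the second variation of its area is nonnegative for every smooth isotopy with compact support in $\R^4\setminus\{0\}$.
\end{definition}

Minimizing cones are stable. The next proposition combines the second variation formula at triple junctions \cite{HMRR,W1} with the separation of variables of \cite{Sims}. Since the exact constant matters for us, we include a proof in Appendix \ref{app}.

\begin{proposition}\label{prop:stability}
If the cone over $X$ is stable, then
\begin{equation}\label{eq:stability}
Q(\varphi)+\tfrac14\|\varphi\|^2\ge0\qquad\text{for all }\varphi\in\W.
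\end{equation}
\end{proposition}

\subsection{Translations and locally constant variations}
Let $\W_0\subset\W$ be the subspace of functions that are constant on each face, and let $N$ be the number of chambers of $X$.

\begin{lemma}\label{lem:dimension}
We have $\dim\W_0\le N-1$.
\end{lemma}

\begin{proof}
Triangulate $\mS^3$ so that $X$ is a subcomplex, and orient the faces by $\nu$. The three sheets induce the same orientation on $\Gamma$. Hence every $\varphi\in\W_0$ defines a real $2$-cycle, with coefficient $\varphi|_F$ on the face $F$. Since $H_2(\mS^3;\R)=0$, this cycle bounds a $3$-chain, whose coefficients must be constant on each chamber. Such chains form a space of dimension $N$, and the fundamental cycle of $\mS^3$ is one of them and has zero boundary.
\end{proof}

\begin{lemma}\label{lem:five}
If $A\not\equiv0$, then $\W$ has a five-dimensional subspace on which $Q\le0$.
\end{lemma}

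\begin{proof}
For $e\in\R^4$, the function $\nu\cdot e$ belongs to $\W$ by \eqref{eq:balance}. Integrating by parts and using \eqref{eq:minimal} and Lemma \ref{lem:common}, we find
\begin{equation}\label{eq:kernel}
Q(\nu\cdot e,\psi)=\int_\Gamma(\xi\cdot e)\sum_j\psi_j=0\qquad\text{for all }\psi\in\W.
\end{equation}
Next, let $c^{(j)}\in\W_0$ equal $1$ on $\Sigma_j$, $-1$ on $\Sigma_{j-1}$, and $0$ on $\Sigma_{j+1}$. By \eqref{eq:balance},
\[
\sum_jQ(c^{(j)})=-2\int_\Sigma|A|^2+2\int_\Gamma\sum_j\kappa_j=-2\int_\Sigma|A|^2<0.
\]
So one of these functions, say $c$, has $Q(c)<0$. By \eqref{eq:kernel}, $Q(\nu\cdot e+tc)=t^2Q(c)\le0$ for all $(e,t)\in\R^4\times\R$.

It remains to check that $(e,t)\mapsto\nu\cdot e+tc$ is injective. If $\nu\cdot e+tc\equiv0$, then $t^2Q(c)=0$, so $t=0$ and $\nu\cdot e\equiv0$. Differentiating gives $A(e^\top,\cdot)\equiv0$, where $e^\top$ is the part of $e$ tangent to $\Sigma$. On the nonempty open set $\{A\ne0\}$, the tensor $A$ is invertible by \eqref{eq:minimal}. So $e^\top=0$ and $e$ is parallel to $x$ throughout this set, which forces $e=0$.
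\end{proof}

\begin{lemma}\label{lem:area}
If the cone over $X$ is stable, then $\Area(X)\ge2\pi N+\frac12\int_\Sigma|A|^2$.
\end{lemma}

\begin{proof}
Let $U$ be a chamber. By Definition \ref{def:X}, near a point of $X$ the set $U$ occupies at most one side or one sector. Thus each component $Z$ of $\partial U$ is a closed orientable surface made of faces glued in pairs along circles. Its Euler characteristic $\chi(Z)$ is the sum of those of its faces.

Define $c=1$ on the faces of $Z$ where $\nu$ points out of $U$, $c=-1$ on the other faces of $Z$, and $c=0$ elsewhere. Along a junction in $Z$ the three values of $c$ are $1,-1,0$, so $c\in\W_0$. By \eqref{eq:stability} and the Gauss--Bonnet formula on each face,
\[
0\le\int_Z\big(\tfrac14-|A|^2\big)+\sum_{F\subset Z}\int_{\partial F}\kappa=2\pi\chi(Z)-\int_Z\big(\tfrac34+\tfrac12|A|^2\big).
\]
Hence $\chi(Z)=2$, and so $\chi(\partial U)\ge2$. Each face lies in the boundary of exactly two chambers. Summing over the chambers, we get $\chi(\Sigma)\ge N$. Finally $\int_{\partial\Sigma}\kappa=0$ by \eqref{eq:balance}, and therefore
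\[
\Area(X)-\tfrac12\int_\Sigma|A|^2=\int_\Sigma K=2\pi\chi(\Sigma)\ge2\pi N.\qedhere
\]
\end{proof}

\section{Positivity of the stability form}\label{sec:positivity}

Throughout this section, the cone over $X$ is assumed to be stable. We show that $Q$ is positive on the $L^2$-orthogonal complement of $\W_0$.

\subsection{Vector-valued test functions}
Let $L\ge0$ be the self-adjoint operator on $L^2(\Sigma)$ associated with the form $\int_\Sigma|\nabla\varphi|^2$ on $\W$. It has compact resolvent, and its kernel is $\W_0$. Fix an orthonormal basis of eigenfunctions $f_i$ with eigenvalues $\lambda_i$, and put $\hat\varphi_i=\lan\varphi,f_i\ran$. Let $\E$ be the space of finite linear combinations of the $f_i$.

The eigenfunctions are smooth up to the boundary. Indeed, use Fermi coordinates on the three collars of $\Gamma$, with $s$ as the common tangential coordinate. The condition defining $\W$ is preserved by translation in $s$ and by multiplication by a common cutoff function, so the usual proof by tangential difference quotients applies. Consequently, every $h\in\E$ satisfies $Lh=-\Delta h$ and the boundary conditions
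\begin{equation}\label{eq:bc}
\sum_jh_j=0,\qquad\partial_{\eta_j}h_j\text{ is independent of }j.
\end{equation}

We let $Q$, $L$ and $\lan\cdot,\cdot\ran$ act on $\R^4$-valued functions componentwise. For example, $Q(\Phi)=\sum_{\alpha=1}^4Q(\Phi^\alpha)$ for $\Phi\in\W^4$. Tangent vector fields on $\Sigma$ are regarded as $\R^4$-valued functions.

\begin{lemma}\label{lem:identity}
Let $h\in\E$, $\varphi\in\W$ and $\Phi=\nabla h+\varphi x$. Then $\Phi\in\W^4$, and
\begin{align}
\|\Phi\|^2&=\|\nabla h\|^2+\|\varphi\|^2,\label{eq:normPhi}\\
Q(\Phi)&=Q(\varphi)+2\|\varphi\|^2-4\lan Lh,\varphi\ran+\|Lh\|^2.\label{eq:QPhi}
\end{align}
\end{lemma}

\begin{proof}
Along $\Gamma$, the relations \eqref{eq:balance} and \eqref{eq:bc} give
\[
\sum_j\nabla h_j=\partial_s\Big(\sum_jh_j\Big)\tau+(\partial_\eta h)\sum_j\eta_j=0.
\]
Also $\sum_j\varphi_jx=0$. Thus $\nabla h$ and $\varphi x$ both lie in $\W^4$. They are pointwise orthogonal, which gives \eqref{eq:normPhi}.

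For a tangent vector $v$, we have
\begin{equation}\label{eq:derivatives}
D_v\nabla h=\nabla_v\nabla h+A(v,\nabla h)\nu-(v\cdot\nabla h)x,\qquad D_v(\varphi x)=(v\cdot\nabla\varphi)x+\varphi v.
\end{equation}
By \eqref{eq:minimal}, it follows that $|D\nabla h|^2-|A|^2|\nabla h|^2=|\nabla^2h|^2+K|\nabla h|^2$. Hence
\begin{equation}\label{eq:Qgrad}
Q(\nabla h)=\int_\Sigma\big(|\nabla^2h|^2+K|\nabla h|^2\big)+\int_{\partial\Sigma}\kappa|\nabla h|^2.
\end{equation}
On $\partial\Sigma$ we have $\nabla^2h(\tau,\tau)=\partial_s^2h+\kappa\,\partial_\eta h$ and $\nabla^2h(\tau,\eta)=\partial_s\partial_\eta h-\kappa\,\partial_sh$. The integrated Bochner formula therefore reads
\begin{align*}
\int_\Sigma\big((\Delta h)^2-|\nabla^2h|^2-K|\nabla h|^2\big)
&=\int_{\partial\Sigma}\big(\Delta h\,\partial_\eta h-\nabla^2h(\nabla h,\eta)\big)\\
&=\int_{\partial\Sigma}\big(\partial_\eta h\,\partial_s^2h-\partial_sh\,\partial_s\partial_\eta h+\kappa|\nabla h|^2\big).
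\end{align*}
By \eqref{eq:bc}, the first two terms of the last integrand vanish when summed over the three sheets. Comparing with \eqref{eq:Qgrad}, we obtain $Q(\nabla h)=\|Lh\|^2$.

Finally, \eqref{eq:derivatives} gives $Q(\varphi x)=Q(\varphi)+2\|\varphi\|^2$ and
\[
Q(\nabla h,\varphi x)=\int_\Sigma\big(\varphi\Delta h-\nabla h\cdot\nabla\varphi\big)=-2\lan Lh,\varphi\ran.
\]
These three identities prove \eqref{eq:QPhi}.
\end{proof}

\subsection{Two improvements of the stability inequality}
Set $R=(L+\frac14)^{-1}$, and define
\[
\delta(\lambda)=4\lambda^2+14\lambda-\frac{19}4,\qquad
q_1(\lambda)=\frac74-\frac1{\lambda+\frac14},\qquad
q_2(\lambda)=\frac{8\lambda(4\lambda-1)}{\delta(\lambda)}-\frac{17}4.
\]

\begin{lemma}\label{lem:first}
For every $\varphi\in\W$,
\begin{equation}\label{eq:first}
Q(\varphi)\ge\tfrac74\|\varphi\|^2-\lan R\varphi,\varphi\ran=\sum_iq_1(\lambda_i)\hat\varphi_i^2.
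\end{equation}
\end{lemma}

\begin{proof}
Take $h=\sum_{i\le m}2(\lambda_i+\frac14)^{-1}\hat\varphi_if_i$, and apply \eqref{eq:stability} to the components of $\Phi=\nabla h+\varphi x$. By Lemma \ref{lem:identity},
\[
0\le Q(\Phi)+\tfrac14\|\Phi\|^2=Q(\varphi)+\tfrac94\|\varphi\|^2-\sum_{i\le m}\frac{4\lambda_i}{\lambda_i+\frac14}\hat\varphi_i^2.
\]
Since $4\lambda/(\lambda+\frac14)-\frac94=q_1(\lambda)$, the claim follows by letting $m\to\infty$.
\end{proof}

The function $q_1$ is positive exactly for $\lambda>\frac9{28}$. To deal with smaller eigenvalues, we will apply \eqref{eq:first} itself to the components of $\Phi$. This requires an upper bound for $\lan R\Phi,\Phi\ran$.

\begin{lemma}\label{lem:resolvent}
Let $g,h\in\E$, $\varphi\in\W$ and $\Phi=\nabla h+\varphi x$. Then
\[
\lan R\Phi,\Phi\ran\le\|\nabla g\|^2+4\|\nabla(h-g)\|^2+4\|\varphi+Lg\|^2.
\]
\end{lemma}

\begin{proof}
Let $V=R\Phi\in\W^4$, and define $\rho\ge0$ by $\rho^2=\lan\Phi,V\ran=\|DV\|^2+\frac14\|V\|^2$. The scalar function $V\cdot x$ belongs to $\W$, so
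\[
\lan(Lg)x,V\ran=\int_\Sigma\nabla g\cdot\nabla(V\cdot x)=\lan\nabla g,V\ran+\int_\Sigma x\cdot D_{\nabla g}V.
\]
Put $\Psi=\nabla(h-g)+(\varphi+Lg)x$. Then
\[
\rho^2=\lan\Psi,V\ran-\int_\Sigma x\cdot D_{\nabla g}V\le\|\Psi\|\,\|V\|+\|\nabla g\|\,\|DV\|\le\big(4\|\Psi\|^2+\|\nabla g\|^2\big)^{1/2}\rho.
\]
Since $\|\Psi\|^2=\|\nabla(h-g)\|^2+\|\varphi+Lg\|^2$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:second}
Every positive eigenvalue $\lambda$ of $L$ satisfies $\delta(\lambda)>0$. If $\varphi\in\W$ is $L^2$-orthogonal to $\W_0$, then
\begin{equation}\label{eq:second}
Q(\varphi)\ge\sum_{\lambda_i>0}q_2(\lambda_i)\hat\varphi_i^2.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:first} to the components of $\Phi=\nabla h+\varphi x$. By Lemmas \ref{lem:identity} and \ref{lem:resolvent}, for all $g,h\in\E$ and $\varphi\in\W$,
\begin{align*}
0\le{}&Q(\varphi)+2\|\varphi\|^2-4\lan Lh,\varphi\ran+\|Lh\|^2-\tfrac74\big(\|\nabla h\|^2+\|\varphi\|^2\big)\\
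&+\|\nabla g\|^2+4\|\nabla(h-g)\|^2+4\|\varphi+Lg\|^2.
\end{align*}
Choose $h=\sum_{i\le m}a_i\hat\varphi_if_i$ and $g=\sum_{i\le m}b_i\hat\varphi_if_i$, with arbitrary real numbers $a_i,b_i$. The inequality becomes
\begin{equation}\label{eq:modes}
0\le Q(\varphi)+\tfrac{17}4\|\varphi\|^2+\sum_{i\le m}\lambda_iP_{\lambda_i}(a_i,b_i)\hat\varphi_i^2,
\end{equation}
where
\[
P_\lambda(a,b)=\big(\lambda+\tfrac94\big)a^2-8ab+(4\lambda+5)b^2-4a+8b.
\]
Minimizing in $b$, we find
\begin{equation}\label{eq:minb}
\min_bP_\lambda(a,b)=\frac{\delta(\lambda)a^2+(12-16\lambda)a-16}{4\lambda+5}.
\end{equation}

Suppose that $\lambda_i>0$ and $\delta(\lambda_i)\le0$. Then $\lambda_i<\frac13$, so $12-16\lambda_i>0$, and \eqref{eq:minb} with $\lambda=\lambda_i$ tends to $-\infty$ as $a\to-\infty$. This contradicts \eqref{eq:modes} for $\varphi=f_i$, and proves the first assertion.

When $\delta(\lambda)>0$, minimizing \eqref{eq:minb} in $a$ gives
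\[
\min_{a,b}P_\lambda(a,b)=-\frac{(6-8\lambda)^2+16\delta(\lambda)}{(4\lambda+5)\delta(\lambda)}=-\frac{8(4\lambda-1)}{\delta(\lambda)}.
\]
Use these minimizing values in \eqref{eq:modes} for each $\lambda_i>0$, and let $m\to\infty$. The series converges because $\lambda_i\to\infty$ and $q_2$ has a finite limit at infinity. If $\varphi\perp\W_0$, then $\|\varphi\|^2=\sum_{\lambda_i>0}\hat\varphi_i^2$, and we obtain \eqref{eq:second}.
\end{proof}

Neither $q_1$ nor $q_2$ is positive on the whole range $\{\lambda>0:\delta(\lambda)>0\}$, but a positive combination of them is.

\begin{proposition}\label{prop:positive}
If $\varphi\in\W$ is nonzero and $L^2$-orthogonal to $\W_0$, then $Q(\varphi)>0$.
\end{proposition}

\begin{proof}
Let $\lambda$ be a positive eigenvalue of $L$, and put $z=28\lambda-9>-9$. By Lemma \ref{lem:second},
\[
z^2+116z+32=196\,\delta(\lambda)>0.
\]
In terms of $z$, we have
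\[
q_1(\lambda)=\frac{7z}{4(z+16)},\qquad q_2(\lambda)=\frac{8(z+9)(z+2)}{z^2+116z+32}-\frac{17}4=\frac{15z^2-1620z+32}{4(z^2+116z+32)}.
\]
We choose the weights so that the linear term of the combined numerator cancels:
\[
809z(z^2+116z+32)+(z+16)(15z^2-1620z+32)=824z^3+92464z^2+512.
\]
Therefore
\[
809\,q_1(\lambda)+7\,q_2(\lambda)=\frac{14\big(z^2(103z+11558)+64\big)}{(z+16)(z^2+116z+32)}>0.
\]
Adding $809$ times \eqref{eq:first} to $7$ times \eqref{eq:second}, we conclude that
\[
816\,Q(\varphi)\ge\sum_{\lambda_i>0}\big(809\,q_1(\lambda_i)+7\,q_2(\lambda_i)\big)\hat\varphi_i^2>0.\qedhere
\]
\end{proof}

\section{Bernstein-type theorem for stable triple junction cones}\label{sec:bernstein}

We now prove Theorem \ref{thm:main1}, in the following equivalent form.

\begin{theorem}\label{thm:bernstein}
Let $X\subset\mS^3$ be a minimal triple junction surface whose cone is stable and not standard. Then $X$ has at least six chambers, and $\Area(X)>12\pi$.
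\end{theorem}

\begin{proof}
We first show that $A\not\equiv0$. Suppose that $A\equiv0$. Then each face lies in a great $2$-sphere. Each component of $\Gamma$ lies in two distinct great $2$-spheres, so it is a great circle. Two great circles in a $2$-sphere intersect, so every face has at most one boundary component, and is a great $2$-sphere or half of one. Thus every component of $X$ is the link of a standard cone. Such a link contains a great circle. It also meets every great circle of $\mS^3$, because each component of its complement lies in an open hemisphere. Hence $X$ is connected and its cone is standard, contrary to the assumption.

By Lemma \ref{lem:five}, $Q\le0$ on a five-dimensional subspace of $\W$. By Proposition \ref{prop:positive}, the orthogonal projection of this subspace to $\W_0$ is injective. Lemma \ref{lem:dimension} then gives $N-1\ge5$. Since $A\not\equiv0$, Lemma \ref{lem:area} gives $\Area(X)>2\pi N\ge12\pi$.
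\end{proof}

\section{Regularity of area minimizing hypersurfaces mod $3$}\label{sec:regularity}

\subsection{A density bound}
Applying \eqref{eq:comparison} to a ball only gives $\Area(X)\le4\pi^2$ for the link of a minimizing cone, and $4\pi^2>12\pi$. We do better with comparison regions that are indented away from the cone. The gain is measured by the following tube estimate of Heintze--Karcher type \cite{HK}.

\begin{lemma}\label{lem:tube}
Let $X$ be a minimal triple junction surface, and let $d$ be the distance to $X$ in $\mS^3$. Then $\Vol\{d<t\}\le2t\Area(X)$ for $0<t<\pi/2$.
\end{lemma}

\begin{proof}
Let $0<d(y)=r<t$, and let $x\in X$ be a nearest point to $y$. The initial direction of the minimizing geodesic from $x$ to $y$ has nonpositive inner product with every vector in the tangent cone of $X$ at $x$. At a point of $\Gamma$, that cone contains $\pm\tau$ and the three vectors $-\eta_j$, and these span $T_x\mS^3$ with nonnegative coefficients. Hence $x\notin\Gamma$, and $y=(\cos r)x\pm(\sin r)\nu$.

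Let $\pm\sigma$, with $\sigma\ge0$, be the principal curvatures at $x$. Since $x$ is a nearest point, $\cos r-\sigma\sin r\ge0$. So the Jacobian of the normal exponential map at this point is $\cos^2r-\sigma^2\sin^2r\in[0,1]$. The lemma follows from the area formula.
\end{proof}

\begin{proposition}\label{prop:density}
The link $X$ of a nonzero minimizing cone $\bC$ in $\R^4$ satisfies $\Area(X)<12\pi$.
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(\R^4)$ be nonnegative. For almost every $t>0$, the set $G=\{f>t\}$ is smooth and $\mH^3(\partial G\cap\spt\bC)=0$. Averaging \eqref{eq:comparison} over the three phases gives $\|\bC\|(G)\le\frac23\mH^3(\partial G)$. By the coarea formula,
\begin{equation}\label{eq:trace}
\int f\,d\|\bC\|\le\frac23\int_{\R^4}|\nabla f|.
\end{equation}
By mollification, \eqref{eq:trace} also holds for nonnegative Lipschitz functions with compact support.

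Let $g\ge0$ be Lipschitz on $\mS^3$, and take $f(rx)=r^{-3}\zeta(\log r)g(x)$. Here $\zeta\ge0$ is a $1$-Lipschitz function equal to $1$ on $[0,\ell]$ and supported in $[-1,\ell+1]$. Dividing \eqref{eq:trace} by $\ell$ and letting $\ell\to\infty$, we obtain
\begin{equation}\label{eq:tracesphere}
\int_Xg\le\frac23\int_{\mS^3}\sqrt{9g^2+|\nabla g|^2}.
\end{equation}

Set $\beta=\pi/4$ and $g=\gamma\circ d$, where
\[
\gamma(t)=\frac{\cos\beta}{\cos(\beta-3t)}\quad\text{for }0\le t\le\frac\beta3,\qquad\gamma(t)=\cos\beta\quad\text{for }t\ge\frac\beta3.
\]
Then $g=1$ on $X$, and the integrand on the right of \eqref{eq:tracesphere} equals $w\circ d$ almost everywhere, where $w=\sqrt{9\gamma^2+(\gamma')^2}$. On $[0,\beta/3]$, the function $w(t)=3\cos\beta/\cos^2(\beta-3t)$ decreases to $3\cos\beta$ and has integral $\sin\beta$. For $t\ge\beta/3$ it is constant. Since $\Vol(\mS^3)=2\pi^2$, Lemma \ref{lem:tube} gives
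\begin{align*}
\int_{\mS^3}w\circ d&=6\pi^2\cos\beta+\int_0^{\beta/3}(-w'(t))\Vol\{d<t\}\,dt\\
&\le6\pi^2\cos\beta+2\Area(X)(\sin\beta-\beta\cos\beta).
\end{align*}
Substituting this into \eqref{eq:tracesphere} and multiplying by $\sqrt2$, we get
\[
\Big(\sqrt2-\frac43+\frac\pi3\Big)\Area(X)\le4\pi^2.
\]
Since $\sqrt2>\frac43$, it follows that $\Area(X)<12\pi$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Suppose first that $T$ is a cone. It is stable, its link is a minimal triple junction surface by Lemma \ref{lem:link}, and the link has area less than $12\pi$ by Proposition \ref{prop:density}. By Theorem \ref{thm:bernstein}, the cone is standard.

In general, \eqref{eq:comparison} gives $\|T\|(B_r)\le2\pi^2r^3$. By the monotonicity formula and Theorem \ref{thm:known}(a), a sequence of blow-downs of $T$ converges to a nonzero minimizing cone $\bC$. We have just seen that $\bC$ is standard, so its density $\Theta$ is $1$ or $\frac32$.

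There is a point $y$ at which $T$ has density at least $\Theta$. If $\Theta=1$, any point of $\spt T$ will do. If $\Theta=\frac32$, we take a triple junction point, which exists by Theorem \ref{thm:known}(b). By the equality case of the monotonicity formula, $\spt T$ is a cone with vertex $y$. Hence $\spt T=y+\spt\bC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
By Theorems \ref{thm:main2} and \ref{thm:known}(a), a nonzero minimizing cone in $\R^{n+1}$ that is invariant under an $(n-3)$-dimensional space of translations is standard. If $n=3$, this applies to all tangent cones of $T$, and (i) follows from Theorem \ref{thm:known}(b),(c).

For (ii) we use quantitative stratification, as in the known bound \cite[Theorem 1.7]{DHMSS}. Call a ball $B_r(y)$ \emph{$\eps$-symmetric} if, after rescaling it to unit size, the varifold of $T$ in it is $\eps$-close to a cone invariant under an $(n-3)$-dimensional space of translations. Fix a compact set $\Omega'\subset\Omega$. We claim that there are $\eps,r_0>0$ such that no ball $B_r(y)$ with $y\in\cS(T)\cap\Omega'$ and $r\le r_0$ is $\eps$-symmetric.

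Otherwise there are $y_i\in\cS(T)\cap\Omega'$ and $r_i\to0$ such that $B_{r_i}(y_i)$ is $\frac1i$-symmetric. By monotonicity and Theorem \ref{thm:known}(a), a subsequence of the rescalings converges to a Euclidean minimizer whose support contains the origin. In $B_1$ this support, and hence each phase, agrees with a cone invariant under an $(n-3)$-dimensional space of translations. By scaling, the resulting cone is a minimizer, so it is standard. Theorem \ref{thm:known}(b) now gives $y_i\notin\cS(T)$ for large $i$. This contradiction proves the claim.

The claim says that $\cS(T)\cap\Omega'$ lies in the quantitative stratum $S^{n-4}_\eps$ of the varifold of $T$, taken at scales below $r_0$. Naber and Valtorta \cite{NV} proved that, for an integral varifold with bounded mean curvature and mass, each stratum $S^k_\eps$ is countably $k$-rectifiable and has locally finite $\mH^k$ measure. This proves (ii).
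\end{proof}

\appendix

\section{Proof of the stability inequality}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:stability}]
Let $Z$ be a smooth vector field on $\mS^3$ with flow $F_t$. Put $\varphi=Z\cdot\nu$, which belongs to $\W$ by \eqref{eq:balance}, and let $a(t)=\Area(F_t(X))$. Write $H_t$, $\nu_t$ and $\eta_{j,t}$ for the mean curvature, normal and conormals of $F_t(\Sigma)$. The first variation formula gives
\[
a'(t)=-\int_{F_t(\Sigma)}H_t\,Z\cdot\nu_t+\int_{F_t(\Gamma)}Z\cdot\sum_j\eta_{j,t}.
\]
Both $H_t$ and $\sum_j\eta_{j,t}$ vanish at $t=0$, so only their derivatives contribute to $a''(0)$. Let a dot denote the covariant derivative along the flow at $t=0$. We have $\dot H=\Delta\varphi+(|A|^2+2)\varphi$ and $\dot\nu=-\nabla\varphi+D_{Z^\top}\nu$. The frame $(\tau,\eta_j,\nu_j)$ stays orthonormal. Using the symmetry of $A$ and Lemma \ref{lem:common}, we obtain
\[
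\dot\eta_j=-(\eta_j\cdot\dot\tau)\tau-(\eta_j\cdot\dot\nu_j)\nu_j=-(\eta_j\cdot\dot\tau)\tau+\big(\partial_\eta\varphi_j+\kappa_j\varphi_j-Z\cdot\xi\big)\nu_j.
\]
By \eqref{eq:balance}, the terms containing $\dot\tau$ and $\xi$ sum to zero. Hence $Z\cdot\sum_j\dot\eta_j=\sum_j\varphi_j(\partial_\eta\varphi_j+\kappa_j\varphi_j)$, and an integration by parts gives
\[
a''(0)=Q(\varphi)-2\|\varphi\|^2.
\]

Now let $\zeta\in C_c^\infty((0,\infty))$, and deform the cone by the isotopy $rx\mapsto rF_{t\zeta(r)}(x)$. Over a compact interval $I$ of radii containing $\spt\zeta$, the deformed cone has area
\[
\int_Ir^2\int_{F_{t\zeta(r)}(\Sigma)}\sqrt{1+t^2r^2\zeta'(r)^2\,(Z\cdot\nu_{t\zeta(r)})^2}\;d\mH^2\,dr.
\]
Differentiating twice at $t=0$ and using stability, we get
\[
0\le a''(0)\int_0^\infty r^2\zeta^2\,dr+\|\varphi\|^2\int_0^\infty r^4(\zeta')^2\,dr.
\]
For logarithmic cutoffs of $\zeta=r^{-3/2}$, the ratio of the second integral to the first tends to $\frac94$. Thus $a''(0)+\frac94\|\varphi\|^2\ge0$, which is \eqref{eq:stability} for $\varphi=Z\cdot\nu$.

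It remains to see that the functions $Z\cdot\nu$ are dense in $\W$. They include all smooth functions supported away from $\Gamma$, so their closure contains $H^1_0(\Sigma)$. By the trace theorem, it is then enough to approximate the trace of a given $\varphi\in\W$ in $H^{1/2}(\partial\Sigma)$. Since $\nu_i\cdot\nu_j=-\frac12$ for $i\ne j$, the field $Z_0=\frac23\sum_j\varphi_j\nu_j$ along $\Gamma$ satisfies $Z_0\cdot\nu_j=\varphi_j$ for each $j$. Approximating $Z_0$ in $H^{1/2}(\Gamma)$ by smooth fields and extending these to $\mS^3$ completes the proof.
\end{proof}

\end{document}
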